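\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\negl}{O(\lambda^{-\infty})}

\title[Decoupling and eigenfunctions of rational polygons]{Decoupling and $L^p$ norms of eigenfunctions of rational polygons and of their restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every rational polygon, and on every translation surface, the sixth powers of the $L^6$ norms of the eigenfunctions with frequency in $[\la,\la+1]$ add up to $O(\la^{1+\ep})$. This is optimal up to $\ep$. Along a full density subsequence of any orthonormal eigenbasis it gives $L^p$ norms $O(\la^\ep)$ for all $p\le 6$, and sup norms $O(\la^{1/3+\ep})$. It also gives a power improvement of the Burq--G\'erard--Tzvetkov restriction bounds for every $2\le p\le\infty$, uniformly over all line segments. For instance, the $L^2$ restriction exponent drops from $1/4$ to $1/12$. For a generic polygon, whose billiard flow is ergodic, the same bounds hold along a subsequence of upper density one. The proof transfers Bourgain--Demeter decoupling to a straight-line flow and controls diffraction by counting saddle connections.
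\end{abstract}

\maketitle

\section{Introduction}

The $L^p$ bounds of Sogge \cite{So88} and the restriction bounds of Burq--G\'erard--Tzvetkov \cite{BGT} are attained on the round sphere. Under dynamical assumptions they can be improved by $o(1)$ or by a power of a logarithm. For full density subsequences this was deduced from quantum ergodicity in \cite{HR,So16}, and by Hezari \cite{He} for restrictions and for billiards with corners. What one expects is much stronger. The model is the conjecture of Iwaniec and Sarnak \cite{IS,Sa} that on a compact hyperbolic surface all $L^p$ norms are $O(\la^\ep)$. Here we prove a bound of that strength, up to and including the critical exponent $p=6$, for almost all eigenfunctions of a class of billiards that are in general neither integrable nor arithmetic.

Let $X$ be a polygon with Dirichlet or Neumann boundary conditions, or a compact flat surface with cone points. Rational polygons and translation surfaces are defined in Section \ref{Defs}. We write $\Delta$ for the positive Laplacian and $\{\psi_j\}$ for an arbitrary orthonormal basis (ONB) of eigenfunctions. We index by \emph{frequency}, so that $\Delta\psi_j=\la_j^2\psi_j$, and we put
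$$\cW_\la=\{j:\ \la\le\la_j\le\la+1\}.$$

\subsection{\textbf{Main estimate: the sixth moment}}
Sogge's bound, proved in this setting by Blair--Ford--Marzuola \cite{BFM}, is $\|\psi_j\|_{L^6}^6\le C\la_j$. Our main result says that nearly the same bound holds for the sum over a whole window.

\begin{theo}\label{Main}
Let $X$ be a rational polygon or a translation surface. For every $\ep>0$ there is $C=C(X,\ep)$ such that, for every ONB of eigenfunctions and every $\la\ge1$,
$$\sum_{j\in\cW_\la}\|\psi_j\|_{L^6(X)}^6\le C\la^{1+\ep}.$$
\end{theo}

Each term is at least $|X|^{-2}$ by H\"older's inequality, and by Weyl's law a window contains on average a multiple of $\la$ terms. So the exponent $1$ cannot be lowered.

\subsection{\textbf{Improved $L^p$ norms, sup norms and restrictions}}
The other norms are controlled by the $L^6$ norm. Set
$$
\sigma(p)=\begin{cases}\frac1{12}& 2\le p\le 3,\\[2pt] \frac14-\frac1{2p}&3\le p\le 6,\\[2pt] \frac13-\frac1p&6\le p\le\infty.\end{cases}
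$$
Let $\Gamma$ be the set of straight segments in $X$ of length at most $1$. In a polygon they may lie on the boundary or end at a corner.

\begin{lem}\label{Restr}
Let $X$ be any polygon or compact flat surface with cone points, and let $\psi$ be an eigenfunction of frequency $\la\ge2$. Then, with $C=C(X)$,
\begin{align*}
\|\psi\|_{L^p(X)}&\le C\la^{\frac13-\frac2p}\|\psi\|_{L^6(X)},&&6\le p\le\infty,\\
\sup_{\gamma\in\Gamma}\|\psi\|_{L^p(\gamma)}&\le C\la^{\sigma(p)}(\log\la)^2\|\psi\|_{L^6(X)},&&2\le p\le\infty.
\end{align*}
\end{lem}

On smooth surfaces the case $p=2$ of the second inequality is due to Bourgain \cite{Bo}. Combining the lemma with Theorem \ref{Main} gives the following.

\begin{theo}\label{Density}
Let $X$ be a rational polygon or a translation surface. For every ONB of eigenfunctions there is a set $S\subset\N$ of full density such that, for every $\ep>0$ and $j\in S$,
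\begin{equation}\label{bounds}
\begin{aligned}
\|\psi_j\|_{L^p(X)}&=O_\ep(\la_j^{\ep}),&&2\le p\le6,\\
\|\psi_j\|_{L^p(X)}&=O_\ep\big(\la_j^{\frac13-\frac2p+\ep}\big),&&6\le p\le\infty,\\
\sup_{\gamma\in\Gamma}\|\psi_j\|_{L^p(\gamma)}&=O_\ep\big(\la_j^{\sigma(p)+\ep}\big),&&2\le p\le\infty.
\end{aligned}
\end{equation}
Moreover, for $\kappa>0$ the number of $j\in\cW_\la$ with $\|\psi_j\|_{L^6}\ge\la^\kappa$ is $O_\ep(\la^{1-6\kappa+\ep})$.
\end{theo}

For $p\ge6$ this saves a factor $\la^{1/6}$ over Sogge's bound. The restriction exponent of \cite{BGT} is $\max(\frac14,\frac12-\frac1p)$. It is lowered by $\frac16$ when $p\le3$ or $p\ge6$, and by at least $\frac18$ in between. The set $S$ does not depend on the segment, and the case $p=2$, which is excluded in \cite{He}, is covered.

\subsection{\textbf{Ergodic polygons}}
The billiard flow of a rational polygon is not ergodic on the whole unit tangent bundle. Approximation gives a weaker statement for polygons whose flow is.

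\begin{cor}\label{Generic}
For each $q\ge3$ there is a residual set of simple $q$-gons with the following properties. The billiard flow is ergodic, and every Dirichlet or Neumann ONB satisfies \eqref{bounds} along a set $S\subset\N$ of upper density one.
\end{cor}

\subsection{\textbf{Remarks}}

\begin{rema}
The proof of Theorem \ref{Main} runs as follows. A beam of width $1/\delta$ keeps its shape over a length $\la/\delta^2$, so it sweeps out an area $\la/\delta^3$. We decouple an eigenfunction into longer and longer beams, until this area is $1$. A beam that meets a corner at only one end causes no trouble, because it can be followed the other way. We stop only at beams blocked at \emph{both} ends, and these lie along saddle connections. A beam of unit mass confined to an area $\alpha$ contributes $\alpha^{-2}$ to the sixth moment. By Masur's counting theorem \cite{Ma}, such beams fill a proportion of about $\alpha^2$ of phase space at most. The two powers cancel.
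\end{rema}

\begin{rema}
Beams are followed for a time $\la^{1/3}$, which corresponds to spectral windows of width $\la^{-1/3}$. The same width is the natural threshold for $L^6$ bounds obtained by decoupling on flat tori; see Demeter--Germain \cite{DG}. A function with spectrum in such a window can have a peak of height $\la^{1/3}$ on a disc of radius $1/\la$. So this method cannot give $\la^\ep$ for any $p>6$.
\end{rema}

\begin{rema}
Theorem \ref{Main} gives no improvement for a prescribed individual eigenfunction, and we do not prove it for irrational polygons. Rationality is used twice: directions are globally defined on the unfolded surface, and saddle connections grow quadratically.
\end{rema}

\subsection{\textbf{Background on eigenfunctions of polygons}}
Kerckhoff--Masur--Smillie \cite{KMS} proved that the flow in almost every direction on a translation surface is uniquely ergodic. Marklof--Rudnick \cite{MR} deduced that almost all eigenfunctions of a rational polygon equidistribute in configuration space; see \cite{HM} for a recent result on quantum mixing. The method of \cite{He} uses only this kind of equidistribution, so it improves the bounds by $o(1)$ away from the corners. Hassell--Hillairet--Marzuola \cite{HHM} showed that every eigenfunction of a polygon has mass near the corners. Concentration along cylinders of periodic orbits was predicted by Bogomolny--Schmit \cite{BoSc} and studied for quasimodes in \cite{FU}.

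For comparison, in nonpositive curvature the gain at $p=6$ proved by Blair--Sogge \cite{BlSo} is logarithmic. Bounds of size $\la^\ep$ are classical on the square torus (see \cite{Zy} for the uniform $L^4$ bound), and Ki \cite{Ki} obtained one at $p=4$ for Hecke--Maass forms on the modular surface.

\subsection{\textbf{Definition of rational polygons and translation surfaces}}\label{Defs}

\begin{defi}
A \emph{translation surface} is a compact connected flat surface $X$ with a finite nonempty set $\cS$ of cone points (angle $2\pi$ is allowed), together with an atlas on $X\setminus\cS$ whose transition maps are translations. Its Laplacian is the Friedrichs extension. A polygon is \emph{rational} if the linear parts of the reflections in its sides generate a finite group. For a simple polygon this means that all angles lie in $\pi\mathbb Q$.
\end{defi}

Finitely many reflected copies of a rational polygon glue together to a translation surface \cite{ZK}. Neumann and Dirichlet eigenfunctions extend to it by even and odd reflection, and remain orthogonal eigenfunctions. So it is enough to prove Theorem \ref{Main} for translation surfaces.

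A \emph{saddle connection} is a segment with endpoints in $\cS$ and no point of $\cS$ in its interior. A closed geodesic in $X\setminus\cS$ lies in a maximal flat \emph{cylinder}, which is bounded by saddle connections. The \emph{holonomy} of a saddle connection, or of the closed geodesics of a cylinder, is its displacement vector in $\R^2$.

\section{Decoupling on a translation surface}\label{SecDec}

In this section and the next, $X$ is a translation surface. We use three known results.

\begin{enumerate}
\item[(A)] (\cite{BFM}, the $L^2\to L^\infty$ cluster bound.) On a compact flat surface with cone points, $\sum_{j\in\cW_\la}|\psi_j(x)|^2\le C\la$ for all $x$ and all $\la\ge1$. In particular $\#\cW_\la\le C\la$.
\item[(B)] (\cite{Ma}.) There are at most $CT^2$ saddle connections of length at most $T$. Each one bounds at most two cylinders, so there are also $O(T^2)$ cylinders of circumference at most $T$.
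\item[(C)] (\cite{BD}.) Let the $\theta$ be arcs of the unit circle of length $O(\varphi)$, with centers separated by a constant multiple of $\varphi$. If $\widehat F_\theta$ is supported within $O(\varphi^2)$ of $\theta$, then
$$\Big\|\sum_\theta F_\theta\Big\|_{L^6(\R^2)}^2\le C_\ep\varphi^{-\ep}\sum_\theta\|F_\theta\|_{L^6(\R^2)}^2 .$$
\end{enumerate}

Fix an integer $n\ge10$, let $\la$ be large, and put
$$K=\la^{2/(3n)}.$$
Constants in $\lesssim$ depend only on $X$ and $n$. We write $\negl$ for a quantity that is $O_m(\la^{-m})$ for every $m$. Let $u=\psi_j$ and $\mu=\la_j$, with $j\in\cW_\la$.

For $y\in\R^2$, we write $x+y$ for the endpoint of the segment that starts at $x$ and has displacement $y$, provided this segment avoids $\cS$. For fixed $y$, the map $x\mapsto x+y$ is defined almost everywhere and preserves area. A convex set $Q\ni0$ is \emph{free at $x$} if $x+y$ is defined for all $y\in Q$. Then $y\mapsto x+y$ is a translation in local charts, though it need not be injective. Also, for $y\in Q$ the set $Q-y$ is free at $x+y$, and $(x+y)+y'=x+(y+y')$ for $y'\in Q-y$.

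To discard tails we need the crude bound
\begin{equation}\label{crude}
\int_\gamma\big(|u|+|\nabla u|\big)\lesssim\la^3,\qquad\gamma\in\Gamma.
\end{equation}
Away from $\cS$ it follows from (A) and interior estimates. Near a point of angle $2\pi m$, write the flat coordinate as $z=\zeta^m$. The equation becomes $\Delta_\zeta u=\mu^2m^2|\zeta|^{2m-2}u$, and it holds weakly across $\zeta=0$. Hence $|\nabla_\zeta u|\lesssim\la^3$ and $|\nabla u|\lesssim\la^3|z|^{1/m-1}$. The integrals of $|z|^{1/m-1}$ over segments are uniformly bounded, which proves \eqref{crude}.

\subsection{Reduction to waves moving to the right}
Let $e_2=(0,1)$. The vertical flow $x\mapsto x+se_2$ defines a unitary group $e^{isD}$ on $L^2(X)$. For $b\in C_c^\infty(\R)$ we have
$$b(D)f(x)=\int_\R\check b(s)f(x-se_2)\,ds .$$
We use this formula at \emph{regular} points, meaning those whose vertical trajectory never meets $\cS$. Almost every point is regular. So are all but countably many points of any non-vertical segment. The operator $D'$ is defined in the same way from the horizontal flow.

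Choose a smooth function $\beta_0$ that equals $1$ on $(-\infty,\frac13]$ and satisfies $\beta_0(t)+\beta_0(1-t)=1$. Put $\beta(s)=\beta_0(s^2)$. Then $\beta$ is supported in $|s|\le\sqrt{2/3}$, and $\beta(\xi_1)+\beta(\xi_2)=1$ on the unit circle.

\begin{lem}\label{Split}
For almost every $x$ with $d(x,\cS)>K/\la$,
$$u(x)=\beta(D/\mu)u(x)+\beta(D'/\mu)u(x)+\negl .$$
\end{lem}

\begin{proof}
Let $w(y)=\zeta(\la y/K)u(x+y)$, where $\zeta$ is a smooth cutoff supported in the unit disc and equal to $1$ for $|y|\le\frac12$. The function
$$g(\xi)=\frac{1-\beta(\xi_1)-\beta(\xi_2)}{|\xi|^2-1}$$
is smooth, and all its derivatives are in $L^2$. So $|y|^m\check g\in L^2$ for every $m$. Applying the multiplier $1-\beta(\xi_1/\mu)-\beta(\xi_2/\mu)$ to $w$ is the same as applying $\mu^{-2}g(\xi/\mu)$ to $(\Delta-\mu^2)w$. The latter function is supported in $|y|\ge K/(2\la)$ and has polynomially bounded $L^2$ norm. So the result is $\negl$ at $y=0$. By \eqref{crude}, removing the cutoff from the two one-dimensional convolutions costs another $\negl$.
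\end{proof}

Put $\omega(\eta)=\sqrt{\mu^2-\eta^2}$ and
\begin{equation}\label{defv}
v=\tfrac12\,\beta(D/\mu)\big(u-i\,\omega(D)^{-1}\partial_1u\big).
\end{equation}
Then $\|v\|_{L^2}\lesssim1$, and $\|v\|_{L^\infty}\lesssim\la^4$ by \eqref{crude}. Changing the sign of the second term in \eqref{defv} amounts to rotating the axes by $\pi$. So Lemma \ref{Split} writes $u$, away from $\cS$, as a sum of four functions of the form \eqref{defv}, one for each rotation of the axes by a multiple of $\pi/2$. It will be enough to estimate $v$.

\subsection{Beams and their propagation}
At \emph{level} $k$, for $1\le k\le n$, we use the parameters
$$\delta=\la K^{-k},\qquad L=\la/\delta^2,\qquad L'=K^2L,\qquad R=K^3/\delta .$$
Thus $L'$ is the value of $L$ at the next level. We have $L/\delta\le1$, with equality at level $n$, where $\delta=\la^{1/3}$. Also $R\le\la^{2/n-1/3}$, which tends to $0$.

Choose $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{m\in\Z}\chi(\eta-m)=1$. Let $\cI_k$ be the family of intervals $I=[\eta_I-\delta,\eta_I+\delta]$ with $\eta_I\in\delta\Z$ that are contained in $[-0.9\la,0.9\la]$. Put
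$$\chi_I(\eta)=\chi\Big(\frac{\eta-\eta_I}{\delta}\Big),\qquad v_I=\chi_I(D)v .$$
By the spectral theorem,
\begin{equation}\label{L2}
v=\sum_{I\in\cI_k}v_I,\qquad \sum_{I\in\cI_k}\|v_I\|_{L^2}^2\lesssim1 .
\end{equation}
The piece $v_I$ travels in the direction
$$e_I=(1,c_I),\qquad c_I=\frac{\eta_I}{\sqrt{\la^2-\eta_I^2}} .$$
The slopes $c_I$ do not depend on $j$. They lie in $[-3,3]$ and are $\delta/\la$-separated. For an interval $J$ and $\rho>0$, let
$$\Pi(J,\rho)=\{te_I+se_2:\ t\in J,\ |s|\le\rho\}.$$
Note that $dt\,ds$ is the area element.

Let $\Theta(\eta)=\omega(\eta)+c_I\eta$. On the doubled interval $2I$ we have $|\Theta'|\lesssim\delta/\la$, and $|\Theta^{(m)}|\le C_m\la^{1-m}$ for $m\ge2$. Suppose $b$ is supported in $2I$ and $|b^{(m)}|\le C_m\delta^{-m}$ for all $m$. Integration by parts gives
\begin{equation}\label{kernel}
\big|(e^{it\Theta}b)^\vee(s)\big|\le C'_m\,\delta\Big(1+\frac{\delta|s|}{1+|t|/L}\Big)^{-m}.
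\end{equation}
In particular, when $|t|\le L'$ the part of this kernel in $|s|\ge R/2$ contributes only $\negl$ to all the integrals below.

\begin{lem}\label{Prop}
Let $|t|\le L'$, and let $J$ be the closed interval with endpoints $0$ and $t$. Suppose that $\Pi(J,R)$ is free at $x$, and that $x$ and $x+te_I$ are regular. Then
$$v_I(x+te_I)=\big(e^{it\Theta(D)}v_I\big)(x)+\negl .$$
\end{lem}

\begin{proof}
Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For $y=\tau e_I+se_2$ with $\tau\in J$, put $w(y)=\zeta(s/R)u(x+y)$, extended by zero in $s$. Write $D_i=-i\partial_{y_i}$. The function $f=(D_1^2+D_2^2-\mu^2)w$ is supported in $R/2\le|s|\le R$. By \eqref{crude}, $\int|f|\,ds$ is polynomially bounded, uniformly in $\tau$.

Let $b(\eta)=\frac12\chi_I(\eta)\beta(\eta/\mu)$ and $z=b(D_2)\big(w+\omega(D_2)^{-1}D_1w\big)$. A direct computation gives $(D_1-\omega(D_2))z=(b/\omega)(D_2)f$. In the coordinates $(\tau,s)$ this reads
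$$\big(D_\tau-\Theta(D_s)\big)z=(b/\omega)(D_s)f .$$
Duhamel's formula and \eqref{kernel} yield
$$z(t,0)=\big(e^{it\Theta(D_s)}z(0,\cdot)\big)(0)+\negl .$$
For $|s|<R/2$, the functions $w$ and $D_1w$ agree with $u$ and $-i\partial_1u$. By \eqref{kernel} and \eqref{crude}, the two sides therefore differ by $\negl$ from $v_I(x+te_I)$ and $e^{it\Theta(D)}v_I(x)$ respectively.
\end{proof}

\subsection{Decoupling of unblocked beams}
For regular $x$, let $J_I(x)$ be the largest open interval $J\ni0$ such that $\Pi(J,2R)$ is free at $x$. Let $\ell_I(x)\in(0,\infty]$ be its length. We call $x$ \emph{blocked} if $\ell_I(x)\le2L'$. For $k<n$, let $B_I$ be the set of blocked points. For $k=n$, let $B_I$ be the set of all regular points. These sets do not depend on $j$.

\begin{lem}\label{Dec}
For $k<n$ and $I\in\cI_k$,
$$\|v_I\|_{L^6(X\setminus B_I)}^2\lesssim\la^{1/n^2}\sum_{I'\in\cI_{k+1},\ I'\cap I\ne\emptyset}\|v_{I'}\|_{L^6(X)}^2+\negl .$$
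\end{lem}

\begin{proof}
We may assume that $I$ meets the support of $\beta(\cdot/\mu)$, since otherwise $v_I=0$. Then $\sum_{I'}\chi_{I'}=1$ on $I$.

If $x$ is not blocked, then $J_I(x)$ contains $[0,L']$ or $[-L',0]$. For $t$ in that interval, apply Lemma \ref{Prop} from the point $x+te_I$ back to $x$. Averaging in $t$ gives
$$|v_I(x)|^6\lesssim\frac1{L'}\int_{-L'}^{L'}\big|e^{-it\Theta(D)}v_I(x+te_I)\big|^6dt+\negl .$$
The map $x\mapsto x+te_I$ preserves area, and $e^{it\Theta(D)}$ differs from $e^{it\omega(D)}$ by a vertical translation. Hence
\begin{equation}\label{virtual}
\|v_I\|^6_{L^6(X\setminus B_I)}\lesssim\frac1{L'}\int_{-L'}^{L'}\big\|(e^{it\omega}\chi_I)(D)v\big\|_{L^6(X)}^6dt+\negl .
\end{equation}

The right side involves only the vertical flow. We claim that on the real line, for $f\in L^6(\R)$,
\begin{equation}\label{line}
\frac1{L'}\int_{-L'}^{L'}\big\|(e^{it\omega}\chi_I)(D_s)f\big\|_6^6\,dt\lesssim\la^{3/n^2}\Big(\sum_{I'\cap I\neq\emptyset}\|\chi_{I'}(D_s)f\|_6^2\Big)^3 .
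\end{equation}
Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-1,1]$ and with $\widehat\phi$ compactly supported. Put
$$F_{I'}(t,s)=\phi(t/L')\,(e^{it\omega}\chi_I\chi_{I'})(D_s)f(s).$$
After a dilation by $\mu$, these functions satisfy the hypothesis of (C) with $\varphi=K^{-k-1}$, because $1/(\la L')=\varphi^2$. Apply \eqref{kernel} at level $k+1$, with $b$ equal to $\chi_I$ times a bump function that is $1$ on $I'$. This gives
$$\|(e^{it\omega}\chi_I\chi_{I'})(D_s)f\|_6\lesssim(1+|t|/L')\|\chi_{I'}(D_s)f\|_6 .$$
So $\|F_{I'}\|_6^6\lesssim L'\|\chi_{I'}(D_s)f\|_6^6$, and \eqref{line} follows from (C).

We finish with Calder\'on's transference argument \cite{Ca}. Apply \eqref{line} to $f_x(s)=\mathbf 1_{|s|\le H}\,v(x+se_2)$ and integrate over $x\in X$. On the right side use Minkowski's inequality,
$$\int_X\Big(\sum_{I'}\|\chi_{I'}(D_s)f_x\|_6^2\Big)^3dx\le\Big(\sum_{I'}\Big(\int_X\|\chi_{I'}(D_s)f_x\|_6^6\,dx\Big)^{1/3}\Big)^3 .$$
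The function $v$ is bounded and the flow preserves area. So for every $b\in C_c^\infty$,
$$\frac1{2H}\int_X\|b(D_s)f_x\|_6^6\,dx\longrightarrow\|b(D)v\|_{L^6(X)}^6\qquad(H\to\infty).$$
Thus \eqref{line} holds with $\R,D_s,f$ replaced by $X,D,v$. Together with \eqref{virtual} this proves the lemma.
\end{proof}

\section{Blocked beams and proof of the sixth moment estimate}

Let $c_0\le1$ be a positive lower bound for the lengths of saddle connections, and hence of closed geodesics. Put $c_1=c_0/8$. For large $\la$ we have $4R\le c_0/2$, and $|e_I|\le4$. So if a saddle connection or closed geodesic has holonomy $w=te_I+se_2$ with $|s|\le4R$, then
\begin{equation}\label{systole}
|t|\ge c_1\qquad\text{and}\qquad|w|\lesssim|t| .
\end{equation}

Suppose that $\ell_I(x)<\infty$. The map $y\mapsto x+y$ extends continuously to the closure of $\Pi(J_I(x),2R)$. By maximality, each of the two vertical sides contains a point that is sent to $\cS$. The segment between these two points is sent to a saddle connection $\sigma_x$. Its holonomy is
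\begin{equation}\label{saddle}
\ell_I(x)\,e_I+se_2\qquad\text{with }|s|\le4R .
\end{equation}
In particular $\ell_I(x)\ge c_1$ for every regular $x$.

\subsection{The exceptional sets}
Fix a level $k$, and let $\alpha$ run over the powers of $2$ in $[\la^{-3},1]$. Put $T=20K^2\alpha\delta$. Call a saddle connection or a cylinder \emph{$(I,\alpha)$-short} if, suitably oriented, it has holonomy $te_I+se_2$ with
$$0<t\le\min(T,2L'),\qquad|s|\le4R .$$
Let $Z_I(\alpha)\subset X$ be the union of the following sets.
\begin{enumerate}
\item[(i)] For each short saddle connection, the points joined to it by a vertical segment of length at most $4R$.
\item[(ii)] For each short cylinder, the two closed collars of area $60K^5\alpha$ along its boundary components. If the cylinder is smaller than that, we take all of it.
\item[(iii)] If $k=n$, every short cylinder with $|s|\le24R\alpha$.
\item[(iv)] If $k=n$ and $\alpha>1/10$, the whole surface.
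\end{enumerate}

\begin{lem}\label{Count}
We have $\displaystyle\sum_{I\in\cI_k}|Z_I(\alpha)|\lesssim K^{10}\alpha^2\la/\delta$.
\end{lem}

\begin{proof}
By \eqref{systole} and (B), there are $O(T^2)$ saddle connections and cylinders that are short for some $I$. A dyadic decomposition shows that the sum of $1/t$ over them is $O(T)$. Here $t$ is the horizontal component of the holonomy, so it does not depend on $I$.

The slopes $c_I$ are $\delta/\la$-separated. So a given holonomy vector satisfies $|s|\le\rho$ for at most $1+2\rho\la/(t\delta)$ intervals $I$. For $\rho=4R$ and $t\le2L'$ this number is $O(R\la/(t\delta))$. Note also that $RT=20K^5\alpha$.

A set of type (i) has area at most $8Rt$. So these sets contribute $O(T^2R^2\la/\delta)$. The sets of type (ii) contribute $O(K^5\alpha\cdot RT\la/\delta)$. Both bounds are $O(K^{10}\alpha^2\la/\delta)$.

For type (iii) we have $\la=\delta^3$ and $t\le T$, so $R\alpha\la/(t\delta)\ge K/20$. Each cylinder therefore occurs for $O(R\alpha\la/(t\delta))$ intervals, and the contribution is $O(\alpha RT\la/\delta)$. Type (iv) contributes $O(\la/\delta)$, and only when $\alpha>1/10$.
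\end{proof}

\begin{lem}\label{Sup}
For $I\in\cI_k$ and $x\in B_I$,
$$|v_I(x)|^2\lesssim\sum_\alpha\frac1\alpha\int_{Z_I(\alpha)}|v_I|^2+\negl .$$
\end{lem}

\begin{proof}
Write $\ell=\ell_I(x)$ and $\ell_*=\min(\ell,L)$. Choose an open interval $J_*\subset J_I(x)$ of length $\ell_*$ that contains $0$. Let $b$ be a bump function on $2I$ that equals $1$ on $I$. For almost every $t\in J_*$, Lemma \ref{Prop} gives
$$v_I(x)=\big((e^{-it\Theta}b)(D)v_I\big)(x+te_I)+\negl .$$
The kernel of this operator has squared $L^2$ norm $O(\delta)$, and it may be truncated to $|s|\le R$. We apply the Cauchy--Schwarz inequality and average over $t\in J_*$. This gives
$$|v_I(x)|^2\lesssim\frac{\delta}{\ell_*}\int_X r(z)\,|v_I(z)|^2\,dz+\negl,$$
where $r(z)$ is the number of $y\in\Pi(J_*,R)$ with $x+y=z$.

Fix $z$ with $r=r(z)\ge1$, and let $\alpha$ be the power of $2$ such that
\begin{equation}\label{alpha}
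\alpha\le\frac{\ell_*}{\delta r}<2\alpha .
\end{equation}
Then $\alpha\le L/\delta\le1$. It is enough to show that $\alpha\ge\la^{-3}$ and $z\in Z_I(\alpha)$. We use two facts. If $x$ is blocked, then $\ell\le2K^2\ell_*$. If $x$ is not blocked, then $k=n$ and $\ell_*=L=\delta$, so that $1/r<2\alpha$.

\smallskip
\emph{Case $r\le5$.} Since $\ell_*\ge\min(c_1,L)\ge1/\la$, we have $\alpha\ge\la^{-3}$. If $x$ is blocked, then $\ell\le2K^2\ell_*\le T$. By \eqref{saddle} the saddle connection $\sigma_x$ is short, and $z$ lies in the corresponding set (i). If $x$ is not blocked, then $\alpha>1/10$ and (iv) applies.

\smallskip
\emph{Case $r\ge6$.} Let $\Pi^+=\Pi(J_I(x),2R)$, and let $\Phi(y)=x+y$ on $\Pi^+$. Cut $J_*$ into three equal parts. Over one of them there are at least $r/3\ge2$ preimages of $z$ in $\Pi(J_*,R)$. We claim that these preimages are collinear.

Suppose instead that $y_1$, $y_1+w$ and $y_1+w'$ are among them, with $w$ and $w'$ independent. The maps $\Phi$ and $\Phi(\cdot+w)$ are local translations that agree at $y_1$. So they agree on the convex set $\Pi^+\cap(\Pi^+-w)$. The same holds for $w'$. The closed parallelogram spanned by $w$ and $w'$ has extent at most $2\ell_*/3$ in $t$ and at most $4R$ in $s$. So $\Pi^+$ contains a translate of it, and $\Phi$ identifies the opposite sides of this translate. We obtain a local translation from the torus $\R^2/(\Z w+\Z w')$ into $X\setminus\cS$. Its image is open and compact, hence equal to $X$. This contradicts $\cS\ne\emptyset$, and the claim is proved.

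It follows that $z$ lies on a closed geodesic, in some cylinder $C$. The collinear preimages differ by integer multiples of its primitive holonomy $w=te_I+se_2$, where we take $t\ge0$. The two extreme ones differ by at least $r/3-1\ge r/6$ such steps. Therefore
$$t\le\frac{2\ell_*}{r}\le4\alpha\delta,\qquad|s|\le\frac{12R}{r}.$$
By \eqref{systole} we have $t\ge c_1$. So $\alpha\ge\la^{-3}$ and $C$ is short. If $x$ is not blocked, then $|s|\le24R\alpha$ and (iii) applies.

Suppose that $x$ is blocked, and let $y_1\in\Pi(J_*,R)$ be a preimage of $z$. The closure of $\Pi^+$ lies within vertical distance
$$d=3R+\ell|s|/t$$
of the line $y_1+\R w$. If the vertical distance from $z$ to the boundary of $C$ were greater than $d$, this whole strip would develop into $C$. Then the closure of $\Pi^+$ would be free at $x$, which it is not. So $z$ lies in a boundary collar of $C$ whose area is at most
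$$dt=3Rt+\ell|s|\le12K^3\alpha+\frac{24K^2\ell_*R}{r}\le60K^5\alpha,$$
where we used \eqref{alpha}. Thus (ii) applies.
\end{proof}

\subsection{Summing over the window}
We now display the dependence on $j$, and write $v_j$ and $v_{j,I}$. If $k<n$ and $L'<c_1/2$, then there are no blocked points at level $k$, because $\ell_I\ge c_1$. At all other levels the following lemma applies.

\begin{lem}\label{Bessel}
Suppose that $L'\ge c_1/2$. Then for $I\in\cI_k$ and every regular $z\in X$,
$$\sum_{j\in\cW_\la}|v_{j,I}(z)|^2\lesssim\delta .$$
\end{lem}

\begin{proof}
The interval $J_I(z)$ contains $J=[0,c_1/3]$ or $J=[-c_1/3,0]$. The map $y\mapsto z+y$ is injective on $\Pi(J,R)$, since otherwise there would be a closed geodesic that violates \eqref{systole}. For $\mu\in[\la,\la+1]$ and $t\in J$, put
$$p_{\mu,t}=\tfrac12e^{-it\Theta}\chi_I\,\beta(\cdot/\mu),\qquad q_{\mu,t}=-i\mu\,p_{\mu,t}/\omega .$$
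These symbols and their $\mu$-derivatives are $O(1)$ and supported in $I$. By Lemma \ref{Prop}, with $\mu=\la_j$,
$$v_{j,I}(z)=\frac1{|J|}\int_J\Big(p_{\mu,t}(D)\psi_j+q_{\mu,t}(D)\frac{\partial_1\psi_j}{\la_j}\Big)(z+te_I)\,dt+\negl .$$
Truncate the kernels to $|s|\le R$. The formula becomes
$$v_{j,I}(z)=g_j(\la_j)+\negl,\qquad g_j(\mu)=\langle\psi_j,F_\mu\rangle+\Big\langle\frac{\partial_1\psi_j}{\la_j},G_\mu\Big\rangle,$$
where $F_\mu,G_\mu\in L^2(X)$ do not depend on $j$. By injectivity and Plancherel's theorem, $F_\mu$, $G_\mu$ and their $\mu$-derivatives have squared norm $O(\delta)$.

The functions $\psi_j$ are orthonormal, and so are the vector fields $\nabla\psi_j/\la_j$. Bessel's inequality now gives
$$\sum_{j\in\cW_\la}|g_j(\la_j)|^2\le2\int_\la^{\la+1}\sum_{j\in\cW_\la}\big(|g_j(\mu)|^2+|g_j'(\mu)|^2\big)\,d\mu\lesssim\delta .$$
This proves the lemma.
\end{proof}

\subsection{\textbf{Proof of Theorem \ref{Main}}}
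For bounded $\la$ the claim holds because the eigenspaces are finite dimensional. So let $\la$ be large. For $j\in\cW_\la$ and $1\le k\le n$, define
\begin{gather*}
A_{j,k}=\sum_{I\in\cI_k}\|v_{j,I}\|_{L^6(X)}^2,\qquad Q_{j,k}=\sum_{I\in\cI_k}\|v_{j,I}\|_{L^\infty(B_I)}^2,\\
m_{j,k}(\alpha)=\sum_{I\in\cI_k}\int_{Z_I(\alpha)}|v_{j,I}|^2 .
\end{gather*}

We first estimate $Q_{j,k}$. It vanishes unless $L'\ge c_1/2$. In that case Lemmas \ref{Count} and \ref{Bessel} give
$$\sum_{j\in\cW_\la}m_{j,k}(\alpha)\lesssim K^{10}\alpha^2\la .$$
By \eqref{L2} we also have $m_{j,k}(\alpha)\lesssim1$, so the same bound holds for $\sum_jm_{j,k}(\alpha)^2$. There are $O(\log\la)$ values of $\alpha$. Lemma \ref{Sup} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{Q}
\sum_{j\in\cW_\la}Q_{j,k}^2\lesssim1+\log\la\sum_\alpha\alpha^{-2}\sum_{j\in\cW_\la}m_{j,k}(\alpha)^2\lesssim K^{10}\la(\log\la)^2 .
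\end{equation}

Next, by H\"older's inequality and \eqref{L2},
$$\sum_{I\in\cI_k}\|v_{j,I}\|^2_{L^6(B_I)}\le\sum_{I\in\cI_k}\|v_{j,I}\|_{L^\infty(B_I)}^{4/3}\|v_{j,I}\|_{L^2(X)}^{2/3}\lesssim Q_{j,k}^{2/3}.$$
Each $I'\in\cI_{k+1}$ meets $O(1)$ intervals of $\cI_k$. So Lemma \ref{Dec} gives
$$A_{j,k}\lesssim\la^{1/n^2}A_{j,k+1}+Q_{j,k}^{2/3}+1\quad(k<n),\qquad A_{j,n}\lesssim Q_{j,n}^{2/3}.$$
Since $\#\cI_1\lesssim K$, we have $\|v_j\|_{L^6}^2\lesssim KA_{j,1}$. Iterating, we obtain
$$\|v_j\|_{L^6}^6\lesssim K^3\la^{3/n}\Big(1+\sum_{k=1}^nQ_{j,k}^2\Big).$$
Summing over $j$ and using \eqref{Q},
$$\sum_{j\in\cW_\la}\|v_j\|_{L^6}^6\lesssim K^{13}\la^{1+3/n}(\log\la)^2\lesssim\la^{1+12/n}.$$

The same bound holds for the other three rotations of the axes. By Lemma \ref{Split}, it then holds for the integral of $\sum_j|\psi_j|^6$ over the set where $d(x,\cS)>K/\la$. The remaining set has area $O(K^2/\la^2)$, and $\sum_{j\in\cW_\la}|\psi_j|^6\lesssim\la^3$ there by (A). So it contributes $O(K^2\la)$. Taking $n>12/\ep$ completes the proof. \qed

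\section{Proofs of the $L^p$ restriction estimates}

\begin{proof}[\textbf{Proof of Lemma \ref{Restr}}]
After doubling a polygon along its boundary, we may assume that $X$ is a closed flat surface with cone points $\cS$.

By (A), the heat operator satisfies $\|e^{-t\Delta}\|_{L^2\to L^\infty}\lesssim t^{-1/2}$ for $t\le1$. It is also a contraction on $L^\infty$, so $\|e^{-t\Delta}\|_{L^6\to L^\infty}\lesssim t^{-1/6}$. Taking $t=\la^{-2}$ gives
\begin{equation}\label{sup}
\|\psi\|_{L^\infty}\lesssim\la^{1/3}\|\psi\|_{L^6}.
\end{equation}
H\"older's inequality now gives the first assertion, and reduces the second to the cases $p=3$ and $p=6$.

We first prove a planar estimate. Suppose that $\nu\ge1$ and $\Delta w=\nu^2w$ on the disc $B_2\subset\R^2$. Let $\gamma_0=[-\frac12,\frac12]\times\{0\}$. We claim that
\begin{equation}\label{planar}
\|w\|_{L^p(\gamma_0)}\lesssim\nu^{\sigma(p)}\log(2\nu)\,\|w\|_{L^6(B_2)},\qquad p=3,6 .
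\end{equation}
For bounded $\nu$ this is an interior estimate. So let $\nu$ be large, and normalize $\|w\|_{L^6(B_2)}=1$.

As in \cite{So16,He}, take a Schwartz function $\rho\ge0$ with $\rho(0)=1$ and with $\widehat\rho$ supported in $[-1,1]$. Put
$$g(\xi)=\frac{\rho(|\xi|-\nu)+\rho(-|\xi|-\nu)}{1+\rho(-2\nu)},\qquad f=w\mathbf 1_{B_2}.$$
The kernel $\check g$ is radial and supported in the unit disc, and $g=1$ on $|\xi|=\nu$. By the mean value formula for the Helmholtz equation, $\check g*f=w$ on $B_1$.

Take a smooth dyadic partition $\beta_M(\xi_2)$, indexed by $M=2^i\sqrt\nu\le8\nu$ with $i\ge0$. The first piece is supported in $|\xi_2|\le2\sqrt\nu$ and the others in $M/2\le|\xi_2|\le2M$. The pieces sum to $1$ for $|\xi_2|\le4\nu$. Put $w_M=\beta_M(D_2)(\check g*f)$. Then $w=\sum_Mw_M+O(1)$ on $\gamma_0$.

The kernel of $\beta_M(D_2)$ is $O_m(M(1+M|y|)^{-m})$. So H\"older's inequality on vertical lines gives
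\begin{equation}\label{r6}
\|w_M\|_{L^6(\gamma_0)}\lesssim M^{1/6}.
\end{equation}
The part $|y|\ge\frac12$ of the convolution is negligible here, because $\|\check g*f\|_\infty\lesssim\nu$.

Let $\varphi=M/\nu\ge\nu^{-1/2}$. For $m=0,1,2$ we have
$$|\partial_{\xi_2}^m(g\beta_M)|\lesssim\varphi^m\big(1+\big||\xi|-\nu\big|\big)^{-4}.$$
The integral of the last factor over $\xi_2\in\operatorname{supp}\beta_M$ is $O(1/\varphi)$, uniformly in $\xi_1$. For the first piece this holds because the support has length $O(1/\varphi)$. For the others it holds because $|\partial_{\xi_2}|\xi||\gtrsim\varphi$ where $|\xi|\le2\nu$. Integrating by parts twice, we get
$$\sup_{\xi_1}\Big|\int g(\xi)\beta_M(\xi_2)e^{iy\xi_2}d\xi_2\Big|\lesssim\varphi^{-1}(1+|y|/\varphi)^{-2}.$$
We apply Plancherel's theorem in the first variable, and then H\"older's inequality, using that $f$ has compact support:
\begin{equation}\label{r2}
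\|w_M\|_{L^2(\gamma_0)}\lesssim\int\varphi^{-1}(1+|y|/\varphi)^{-2}\|f(\cdot,y)\|_{L^2}\,dy\lesssim\varphi^{-1/6}=(\nu/M)^{1/6}.
\end{equation}
The $L^3$ norm is at most the geometric mean of the $L^2$ and $L^6$ norms. So \eqref{r6} and \eqref{r2} give $\|w_M\|_{L^3(\gamma_0)}\lesssim\nu^{1/12}$. Summing this bound and \eqref{r6} over $M$ proves \eqref{planar}.

Now let $\gamma\in\Gamma$. It enters a small fixed neighborhood of $\cS$ a bounded number of times. During each visit the distance to the cone point has the form $\sqrt{b^2+s^2}$, where $s$ is arclength. Hence the part of $\gamma$ within $C/\la$ of $\cS$ has length $O(1/\la)$. By \eqref{sup} it contributes $O(\la^{1/3-1/p}\|\psi\|_{L^6})$, and $\frac13-\frac1p\le\sigma(p)$.

If $C$ is large, the rest of $\gamma$ is covered by $O(\log\la)$ segments, each of some length $d\in[1/\la,1]$ and centered in an embedded flat disc of radius $2d$. By scaling, \eqref{planar} bounds the $L^p$ norm on such a segment by a constant times
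$$d^{\frac1p-\frac13}(\la d)^{\sigma(p)}\log\la\;\|\psi\|_{L^6}\le\la^{\sigma(p)}\log\la\;\|\psi\|_{L^6}.$$
Adding the pieces completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Density}}]
The last assertion follows from Theorem \ref{Main} and Chebyshev's inequality. By Weyl's law, each of the sets
$$S_m=\{j:\ \la_j\ge2,\ \|\psi_j\|_{L^6}\le\la_j^{1/m}\}$$
therefore has full density. These sets decrease in $m$. A diagonal argument gives a set $S\subset S_1$ of full density such that $S\setminus S_m$ is finite for every $m$. Now \eqref{bounds} follows from H\"older's inequality and Lemma \ref{Restr}.
\end{proof}

\section{$L^p$ norms on generic polygons}

\begin{proof}[\textbf{Proof of Corollary \ref{Generic}}]
Simple $q$-gons with no straight angle form an open subset of $\R^{2q}$. Rational polygons are dense in it, as one sees by slightly rotating each side. Fix the boundary condition. Let $F_N(\Omega)$ be the supremum of $\sum_{j\le N}\|\psi_j\|_{L^6}^6$ over all orthonormal choices of the first $N$ eigenfunctions of $\Omega$.

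The function $F_N$ is upper semicontinuous. Indeed, if $\Omega_i\to\Omega$, there are piecewise affine homeomorphisms $\Omega\to\Omega_i$ whose derivatives tend uniformly to the identity. By the min-max principle the eigenvalues converge. Take any orthonormal choice of the first $N$ eigenfunctions of $\Omega_i$. Their pullbacks are bounded in $H^1(\Omega)$. Along a subsequence they converge, weakly in $H^1$ and strongly in $L^6$, to such a choice for $\Omega$.

It follows that the set
$$U_m=\{\Omega:\ F_N(\Omega)<N^{1+1/m}\text{ for some }N>m^m\}$$
is open. By Theorem \ref{Main} and Weyl's law it contains every rational polygon, so it is dense. The polygons with ergodic billiard flow form a residual set by \cite{KMS}. We intersect this set with all the $U_m$, for both boundary conditions.

Let $\Omega$ lie in the intersection, fix an ONB, and let $N_m$ be an integer as in the definition of $U_m$. The set
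$$E_m=\{j:\ \sqrt{N_m}\le j\le N_m,\ \|\psi_j\|_{L^6}^6\le N_m^{2/m}\}$$
has at least $N_m(1-N_m^{-1/2}-N_m^{-1/m})$ elements. So $S=\bigcup_mE_m$ has upper density one. On $E_m$ we have $\|\psi_j\|_{L^6}^6\le j^{4/m}$, and each $E_m$ is finite. Hence $\|\psi_j\|_{L^6}=O_\ep(\la_j^\ep)$ along $S$. H\"older's inequality and Lemma \ref{Restr} give \eqref{bounds}.
\end{proof}

\end{document}
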